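# The scaling limit of the symbiotic branching interface as a free boundary problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the symbiotic branching model on the line, two diffusing populations branch only where they overlap, with noises of correlation $\varrho$. Blath, Hammer and Ortgiese characterized its diffusive scaling limit by a martingale problem and asked for an explicit description. We give one for every $\varrho\in(-1,1)$. The limit solves a free boundary problem driven by one planar Brownian motion and a random clock. The clock is singular, and it stops exactly during the cone excursions of the Brownian motion. Each population solves a closed heat equation with a discontinuous noise coefficient, which we show to have a pathwise unique strong solution for every singular clock. Hence the clock and either Brownian coordinate alone determine the interface. Both populations vanish at the interface, so the formula proposed for the quadratic variation of the limit fails. We prove a corrected version.

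## 1. Introduction

### 1.1. The model and its interface

The symbiotic branching model of Etheridge and Fleischmann [7] is the nonnegative solution of

$$\partial_tu=\tfrac12\Delta u+\sqrt{\gamma uv}\,\dot W^1,\qquad \partial_tv=\tfrac12\Delta v+\sqrt{\gamma uv}\,\dot W^2,\tag{1.1}$$

where $\gamma>0$ and $\dot W^1,\dot W^2$ are space-time white noises with correlation $\varrho$. The case $\varrho=0$ is the mutually catalytic model of Dawson and Perkins [4]. We start from $(u_0,v_0)=(1_{\mathbb R^-},1_{\mathbb R^+})$. Diffusive rescaling then amounts to letting $\gamma\to\infty$.

For $\varrho=-1$, Tribe [15] showed that the limit consists of two flat populations separated by a Brownian motion. Hammer, Ortgiese and Völlering [9] extended this description to general bounded initial data. For $\varrho\in(-1,0)$, Blath, Hammer and Ortgiese [2] proved convergence to the unique solution of a martingale problem with a separation-of-types condition. Hammer and Ortgiese [8] showed that the interface of this limit is a single point at each fixed time.

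The martingale problem leaves the quadratic variation unspecified and does not say how the interface moves. On a lattice, the infinite rate model solves explicit jump equations [5, 10]. Finding a description in continuous space is the main open problem of [2, Remark 1.16], and it is raised again in [3, 8, 9]. Assuming an interface process $I$ at which the limiting densities are regular, [2] suggests that the total quadratic variation is

$$\Lambda_t=\frac1{|\varrho|}\int_0^t u_r(I_r-)\,v_r(I_r+)\,dr.\tag{1.2}$$

### 1.2. Main results and open problems

We describe the populations by their cumulative masses and the point at which these balance:

$$U^\gamma_t(x)=\int_x^\infty u_t,\qquad V^\gamma_t(x)=\int_{-\infty}^xv_t,\qquad J^\gamma_t=\inf\{x:U_t^\gamma(x)\le V^\gamma_t(x)\}.$$

Let $\psi=1/\cosh$. Let $\mathcal H$ be the Fréchet space of functions $f$ with $\int f(x)^2\psi(\lambda x)\,dx<\infty$ for all $\lambda\in(0,1]$. Convergence of monotone functions in $\mathcal H$ implies convergence of their derivatives as tempered measures, which is the topology used in [2].

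There will be two time variables: real time $t$ and Brownian time $s$.

**Definition 1.1.** A *clock* is a continuous, adapted, nondecreasing process $(\tau_s)$ with $\tau_0=0$. It is *singular* if almost surely $d\tau_s\perp ds$. We put $\Lambda_t=\inf\{s:\tau_s>t\}$ and write $\bar X_t=X_{\Lambda_t}$ for any process $X$.

Given a clock and standard Brownian motions $M,N$ in the same filtration, consider

$$dU_s=\tfrac12\Delta U_s\,d\tau_s+1_{\{U_s>0\}}\,dM_s,\qquad U_0(x)=x^-,\tag{1.3}$$

$$dV_s=\tfrac12\Delta V_s\,d\tau_s+1_{\{V_s>0\}}\,dN_s,\qquad V_0(x)=x^+.\tag{1.4}$$

A solution is a nonnegative, continuous, adapted $\mathcal H$-valued process that satisfies the equation when tested against $C_c^\infty$. We require $U_s$ to be nonincreasing and $V_s$ to be nondecreasing in $x$. Their *free boundaries* are $R_s=\sup\{U_s>0\}$ and $L_s=\inf\{V_s>0\}$.

The noise coefficient is discontinuous and degenerate. Our first result shows that a singular clock nevertheless makes the equation well posed. No independence between $M$ and $\tau$ is assumed.

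**Theorem 1.2.** *If $\tau$ is singular, then (1.3) has exactly one solution. It is adapted to the augmented filtration of $(M,\tau)$. It is the limit in probability in $C([0,\infty),\mathcal H)$, as $m\downarrow0$, of the solutions of the Lipschitz equations*

$$dU^m_s=\tfrac12\Delta U^m_s\,d\tau_s+\min\{(U^m_s)^+/m,\,1\}\,dM_s,\qquad U_0^m=U_0.\tag{1.5}$$

The same holds for (1.4) by reflection. To obtain the scaling limit, it suffices to ask that the two free boundaries agree.

**Definition 1.3.** A solution of the free boundary problem $(\mathbf{FB})^\varrho$ consists of a planar Brownian motion $B=(M,N)$ with correlation $\varrho$, a clock with $\tau_\infty=\infty$, and solutions of (1.3) and (1.4), such that almost surely $R_s=L_s$ for Lebesgue-almost every $s$.

Neither singularity of the clock nor any moment condition is part of this definition. The following is our main result.

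**Theorem 1.4.** *Let $\varrho\in(-1,1)$.*

*(a) The problem $(\mathbf{FB})^\varrho$ has a solution, and $(\bar U,\bar V)$ has the same law for all solutions. As $\gamma\to\infty$, $(U^\gamma,V^\gamma)$ converges to this law in the Meyer–Zheng topology and in finite-dimensional distributions. For $\varrho\le0$ it also converges in $C([0,\infty),\mathcal H^2)$.*

*(b) In every solution, almost surely $R_s=L_s=:I_s$ for all $s$. The path $\bar I$ is continuous, with local modulus $O(\sqrt{h\log(1/h)})$. Jointly with (a), $J^\gamma$ converges in law to $\bar I$, locally uniformly.*

*(c) In every solution the clock is singular. Consequently $U$ and the interface $I$ are measurable functions of $(M,\tau)$ alone, obtained from (1.5). Likewise $V$ and $I$ are measurable functions of $(N,\tau)$ alone.*

For $\varrho<0$, part (a) identifies the process constructed in [2]. Part (c) contrasts with Tribe's case $\varrho=-1$, where $\tau_s=s$ and $I=M$.

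The set on which the clock runs can be read off from $B$. Call $[a,b]$, with $a<b$, a *cone interval* if $M_s\ge M_a$ and $N_s\ge N_a$ for all $s\in[a,b]$. Almost surely there are none when $\varrho\le0$ [14].

**Theorem 1.5.** *In every solution of $(\mathbf{FB})^\varrho$, almost surely, $\tau$ is constant on a nondegenerate interval if and only if that interval lies in a cone interval. On a maximal cone interval $[a,b]$ the interface is at rest, and the two populations have atoms there with masses $B_s-B_a$.*

Finally we return to (1.2). Write $\mu_s=-\partial_xU_s$ and $\nu_s=\partial_xV_s$ for the two populations.

**Theorem 1.6.** *(a) For $\varrho\in(-1,1)$ and every $t>0$,*

$$r^{-1}(\bar\mu_t+\bar\nu_t)([\bar I_t-r,\bar I_t+r])\to0\quad\text{in probability as }r\downarrow0.$$

*(b) For $\varrho\in(-1,0)$, in probability,*

$$\Lambda_t=\frac1{|\varrho|}\lim_{k\to\infty}\int_0^t\big\langle\bar\mu_r,ke^{-k|\cdot-\bar I_r|}\big\rangle\big\langle\bar\nu_r,ke^{-k|\cdot-\bar I_r|}\big\rangle\,dr.$$

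Thus (1.2) has the right constant, but the boundary limit must be taken outside the time integral. Taken inside, it gives zero.

**Remark 1.7.** For $\varrho\le0$, $\bar M$ is a continuous local martingale with bracket $\Lambda$, so it determines $(M,\tau)$. This one real-valued process therefore determines the interface and the whole first population.

For $\varrho>0$, the clock runs on the ancestor-free times of Duplantier, Miller and Sheffield. By [6, Proposition 1.13], $B$ restricted to these times and parametrized by local time is a pair of independent stable processes. Their index $\pi/\arccos(-\varrho)$ is the critical moment exponent of [1].

**Remark 1.8 (Open problems).** The statements about $U$ and $V$ given the clock are pathwise. For the full problem we prove only uniqueness in law of $(\bar U,\bar V)$. We do not know whether $\tau$ is a function of $B$. A proof of this might also treat populations with different diffusion constants, for which the self-duality used here is unavailable.

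### 1.3. Strategy of proof and organization of the paper

Section 2 bounds the noise acting where $U$ is small but positive. The normalized bound is finite for every clock and tends to zero for singular clocks. The second fact gives Theorem 1.2 in Section 3. The first is used in Section 4 to show that the clock in $(\mathbf{FB})^\varrho$ must be singular. That section also contains the other path properties. Section 5 shows that limit points of (1.1) solve $(\mathbf{FB})^\varrho$, and Section 6 proves uniqueness in law. The Appendix treats the linear equation.

Several tools come from earlier work. Cumulative masses were used to obtain pathwise uniqueness for super-Brownian motion by Xiong [16]. Section 3 follows the method of Yamada and Watanabe [17]. Without the Laplacian, the equation for $U-V$ is the perturbed Tanaka equation of Prokaj [13], although we do not use his argument. Brownian motion in a quadrant is central in [1, 4]. The time change in Section 5 is in the spirit of Kurtz [11]. Section 6 uses Mytnik's duality function [12] and the smoothing argument of [2, Section 5].

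*Notation.* Filtrations satisfy the usual conditions. The heat kernel and semigroup of $\frac12\Delta$ are $p_t$ and $S_t$. We set $\zeta=\zeta_K=\inf\{s:s+\tau_s\ge K\}$. Constants $c,C$ may depend on $K$ and $\varrho$. Note that $|\psi''|\le\psi\le1$.

## 2. A bound on the noise near the free boundary

Fix $M$, $\tau$ and $K$. Call $(Y,g)$ *admissible* if

$$dY=\tfrac12\Delta Y\,d\tau+g\,dM,\qquad Y_0(x)=x^-,$$

where $g$ is predictable with values in $[0,1]$, $Y\ge0$, and both are nonincreasing in $x$. Put

$$\kappa(m)=\sup_{(Y,g)\text{ admissible}}\frac1m\,\mathbb E\int_0^\zeta\!\!\int\psi\,1_{\{Y_s\le m\}}\,g_s^2\,dx\,ds.$$

**Proposition 2.1.** *The function $\kappa$ is bounded on $(0,1]$. If $\tau$ is singular, then $\kappa(m)\to0$ as $m\downarrow0$.*

*Proof.* Fix $\varepsilon\in(0,1]$ and let $r=\varepsilon m$. For a smooth probability density $\chi$ supported in $[0,1]$, write

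$$Y^r(x)=\int\chi(y)Y(x+ry)\,dy=:\chi_r*Y(x),$$

and define $g^r$ in the same way. Monotonicity gives $Y^r\le Y$, $g^r(x)\ge g(x+r)$ and $w:=-\partial_xY^r\ge0$.

*Step 1: Itô's formula.* Choose a concave $f\in C^2[0,\infty)$ with $f(0)=0$, constant on $[2m,\infty)$, and with $1_{[0,m]}\le m|f''|\le1$. Then $0\le f\le4m$ and

$$df(Y^r)=\tfrac12\big(\Delta f(Y^r)+|f''(Y^r)|w^2\big)d\tau-\tfrac12|f''(Y^r)|(g^r)^2ds+f'(Y^r)g^r\,dM.$$

Integrating against $\psi$ gives

$$\mathbb E\int_0^\zeta\!\!\int\psi|f''(Y^r)|(g^r)^2dx\,ds\le Cm+\mathbb E\int_0^\zeta\!\!\int|f''(Y^r)|w^2dx\,d\tau.\tag{2.1}$$

If $Y^r(x)\le2m$, then $\int_x^\infty w\le2m$, and hence

$$w(x)^{3/2}\le\tfrac32\int_x^\infty w^{1/2}|w'|\le\tfrac32\sqrt{2m}\,\|w'\|_2.$$

Also $\int|f''(Y^r)|w\,dx\le\int_0^\infty|f''|\le2$. The last spatial integral in (2.1) is therefore at most $C(m\|w'\|_2^2)^{1/3}$. Since $\int(g(x)^2-g(x+r)^2)\,dx\le r$, we obtain

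$$\frac1m\mathbb E\int_0^\zeta\!\!\int\psi1_{\{Y\le m\}}g^2\le C(\varepsilon+m)+C\varepsilon^{-1/3}\,\mathbb E\int_0^{\tau_\zeta}\big(r\|\bar w_t'\|_2^2\big)^{1/3}dt.\tag{2.2}$$

*Step 2: the gradient.* We have $Y_0''=\delta_0$, and $\partial_xg_s$ is a measure of total variation at most one. By Lemma A.1(b), on $\{t<\tau_\zeta\}$,

$$-\bar w_t'=S_t\chi_r+\int_0^{\zeta}1_{\{\tau_s\le t\}}\,(S_{t-\tau_s}\chi_r)'*\partial_xg_s\;dM_s.\tag{2.3}$$

Here $\|S_t\chi_r\|_2^2\le Ct^{-1/2}$ and $\|(S_h\chi_r)'\|_2^2\le C(r^2+h)^{-3/2}$. After multiplication by $\sqrt r$, the $L^2(\mathbb R)$-valued stochastic integral in (2.3) has bracket at most $C\lambda_r(t)$, where

$$\lambda_r(t)=\int_0^\zeta1_{\{\tau_s\le t\}}\frac{r\,ds}{(r^2+t-\tau_s)^{3/2}},\qquad\int_0^\infty\lambda_r(t)\,dt\le2K.$$

By the Burkholder–Davis–Gundy inequality with exponent $2/3$, the last expectation in (2.2) is at most

$$\omega(r):=C\,\mathbb E\int_0^K\big(\lambda_r(t)+rt^{-1/2}\big)^{1/3}dt.$$

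This does not depend on $(Y,g)$ and is bounded for $r\le1$. Taking $\varepsilon=1$ proves the first claim.

Now let $\tau$ be singular. The image $\ell$ of $1_{[0,\zeta]}ds$ under $\tau$ is then a singular measure. Thus $\ell([t-h,t])=o(h)$, and hence $\lambda_r(t)\to0$, for almost every $t$. The functions $\lambda_r^{1/3}$ are bounded in $L^3(dt\,d\mathbb P)$, so $\omega(r)\to0$. Let $m\downarrow0$ and then $\varepsilon\downarrow0$ in (2.2). ∎

**Corollary 2.2.** *Let $\tau$ be singular with $\tau_\infty=\infty$, and let $U$ solve (1.3) with finite free boundary. Then for almost every $t$, $r^{-1}\bar\mu_t([\bar R_t-r,\bar R_t])\to0$ in probability.*

*Proof.* For almost every $t$, $\lambda_r(t)\to0$ almost surely for every integer $K$. By (2.3) and Lenglart's inequality, $r\|\bar w_t'\|_2^2\to0$ in probability. Since $\bar w_t$ vanishes to the right of $\bar R_t$,

$$\bar\mu_t([\bar R_t-r,\bar R_t])\le\int_{\bar R_t-2r}^{\bar R_t}\bar w_t\le(2r)^{3/2}\|\bar w_t'\|_2.\qquad∎$$

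## 3. Pathwise uniqueness

*Proof of Theorem 1.2.* Let $\sigma_m(y)=\min\{y^+/m,1\}$ and $\sigma_0(y)=1_{\{y>0\}}$. By Lemma A.1(a), Picard iteration gives a unique solution $U^m$ of (1.5), adapted to the filtration of $(M,\tau)$.

Equation (1.5) preserves the order of initial data. To see this, apply Lemma A.1(c) to an approximation $f$ of $y^+$ that vanishes on $(-\infty,0]$ and has $0\le f''\le(2/\delta)1_{[0,\delta]}$. The error term is $O(\delta/m^2)$. Comparing $U^m$ with zero and with its own translates shows that $(U^m,\sigma_m(U^m))$ is admissible. If $U^0$ is any solution of (1.3), then $(U^0,\sigma_0(U^0))$ is also admissible.

Let $0\le n\le m$. If $|y-y'|\le m$ and $\max(y,y')>2m$, then $\sigma_m(y)=\sigma_n(y')=1$. Hence

$$1_{\{|y-y'|\le m\}}(\sigma_m(y)-\sigma_n(y'))^2\le1_{\{y\le2m\}}\sigma_m(y)^2+1_{\{y'\le2m\}}\sigma_n(y')^2.$$

Apply Lemma A.1(c) with $(|y|-m)^+\le f(y)\le|y|$ and $0\le f''\le(2/m)1_{[-m,m]}$. This gives

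$$\sup_s\,\mathbb E\int\psi\,|U^m_{s\wedge\zeta}-U^n_{s\wedge\zeta}|\,dx\le C\big(m+\kappa(2m)\big).\tag{3.1}$$

The right-hand side tends to zero by Proposition 2.1. The case $n=0$ proves uniqueness.

For existence, (3.1) shows that $U^m$ converges in $L^1(\psi\,dx\,ds\,d\mathbb P)$ up to time $\zeta$. Let $g$ be a weak $L^2$ limit point of $\sigma_m(U^m)$. It is predictable with values in $[0,1]$. The solution map of the linear equation is bounded and affine, hence weakly continuous. The limit $U$ is therefore the solution of the linear equation with coefficient $g$. It is nonnegative and nonincreasing in $x$.

On $\{U>0\}$ we have $\sigma_m(U^m)\to1$ in measure, so $g=1$ there. For $0\le\phi\in C_c^\infty$, the occupation times formula for the semimartingale $\langle U_s,\phi\rangle$ gives

$$\int_0^\zeta1_{\{\langle U_s,\phi\rangle=0\}}\langle g_s,\phi\rangle^2\,ds=0.\tag{3.2}$$

The set $\{U_s=0\}$ is an interval. Using countably many $\phi$, we conclude that $g=0$ almost everywhere on it. Thus $g=1_{\{U>0\}}$, and $U$ solves (1.3).

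Weak convergence of $[0,1]$-valued functions to an indicator is strong convergence. Lemma A.1(a) now gives the asserted uniform convergence. Since $K$ was arbitrary, the proof is complete. ∎

## 4. Properties of solutions of the free boundary problem

Fix $\varrho\in(-1,1)$ and a solution of $(\mathbf{FB})^\varrho$. By continuity $U_sV_s=0$ for all $s$, so $R_s\le L_s$.

Since $S_tV_0\ge V_0$, Lemma A.1(a) with weight $\psi(\cdot-x)$ gives

$$\mathbb P\Big(\sup_{s\le\zeta}L_s>x+1\Big)\le C(x-1)^{-2},\qquad x>1.\tag{4.1}$$

Together with its mirror image, this shows that $R$ and $L$ are locally bounded. Put $I=R$. The tempered measures $\mu_s$ and $\nu_s$ are carried by $(-\infty,R_s]$ and $[L_s,\infty)$. They satisfy

$$d\mu_s=\tfrac12\Delta\mu_s\,d\tau_s+\delta_{I_s}dM_s,\qquad d\nu_s=\tfrac12\Delta\nu_s\,d\tau_s+\delta_{I_s}dN_s.\tag{4.2}$$

For fixed $(T,y)$ let $Z_s=(S_{T-\tau_s}\mu_s(y),S_{T-\tau_s}\nu_s(y))$. By Lemma A.1(b), as long as $\tau_s<T$,

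$$dZ_s=p_{T-\tau_s}(y-I_s)\,dB_s.\tag{4.3}$$

### 4.1. Continuity of the interface

**Proposition 4.1.** *Almost surely $R_s=L_s$ for all $s$, and $I_s=\bar I_{\tau_s}$, where $\bar I$ has local modulus $O(\sqrt{h\log(1/h)})$.*

*Proof.* By (4.3), $Z$ is a time-changed nondegenerate planar Brownian motion that stays in the closed quadrant. Its coordinates initially sum to one. Comparison with a half-plane shows that it enters $[0,h^4]^2$ with probability at most $Ch^4$. Each coordinate is a nonnegative local martingale, so it reaches $h^4$ after having been below $h^8$ with probability at most $h^4$.

Take $h=2^{-n}$ and the grid of points $(T,y)\in(h\mathbb Z)^2$ with $0<T\le n$ and $|y|\le n$. By Borel–Cantelli, for large $n$ none of these events occurs at any grid point.

Let $s\le s'\le\zeta$ with $\tau_{s'}-\tau_s\le h$. Let $x\in[R_s,L_s]$ and $x'\in[R_{s'},L_{s'}]$, and set $d=11\sqrt{h\log(1/h)}$. Suppose that $x'>x+3d$. Choose a grid point with

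$$x+d\le y\le x'-d,\qquad \tau_{s'}+h\le T\le\tau_{s'}+2h.$$

Both $Z^1_s$ and $Z^2_{s'}$ are at most $C(\omega)h^{-1/2}e^{-d^2/(12h)}$, which is less than $h^8$ for large $n$. It follows that $Z^1_{s'}<h^4$. Thus $Z_{s'}\in[0,h^4]^2$, a contradiction. The case $x'<x-3d$ is symmetric.

Therefore $|x-x'|\le3d$. Taking $s=s'$ gives $R=L$, and the other claims follow. ∎

### 4.2. Atoms and cone intervals

Let $a(s)=\inf\{a:\tau_a=\tau_s\}$ and $z_s=B_s-B_{a(s)}$.

**Lemma 4.2.** *Almost surely, for all $s$, the measures $\mu_s,\nu_s$ have no atoms outside $I_s$, and $(\mu_s(\{I_s\}),\nu_s(\{I_s\}))=z_s$.*

*Proof.* Both $\tau$ and $I$ are constant on $[a(s),s]$. By (4.2) and symmetry, it suffices to show that $\mu_a$ has no atoms whenever $a>0$ and $\tau_s<\tau_a$ for all $s<a$.

Fix $\eta,r\in(0,1)$. For $(T,y)\in r^2\mathbb N\times r\mathbb Z$ and integers $0\le j\le K/\eta$, put

$$g^{T,y}_s=r\,p_{T+r^2-\tau_s}(y-I_s)1_{\{\tau_s\le T\}},\qquad X_j^{T,y}=\sup_{j\eta\le s\le(j+2)\eta}\Big|\int_{j\eta}^sg^{T,y}\,dM\Big|.$$

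We have $\sum_{T,y}(g_s^{T,y})^4\le C\sum_nn^{-3/2}$. The Burkholder–Davis–Gundy and Cauchy–Schwarz inequalities give

$$\mathbb E(X_j^{T,y})^4\le C\eta\,\mathbb E\int_{j\eta}^{(j+2)\eta}(g^{T,y})^4ds.$$

Hence $X^{(r)}=\sup_{j,T,y}X_j^{T,y}$ satisfies $\mathbb E(X^{(r)})^4\le C\eta$, uniformly in $r$.

Suppose that $a\in(\eta,K]$ is a time as above and that $\mu_a$ has an atom of mass $m$. Choose $j$ with $(j+1)\eta<a\le(j+2)\eta$. Choose $T\in[\tau_a,\tau_a+r^2)$, and $y$ within distance $r$ of the atom. By (4.3),

$$cm\le rS_{T+r^2-\tau_a}\mu_a(y)\le rS_{T+r^2-\tau_{j\eta}}\mu_{j\eta}(y)+X^{(r)}.$$

The first term on the right vanishes as $r\downarrow0$, because $\tau_{j\eta}<\tau_a$. By Fatou's lemma, all such masses are bounded by a random variable with fourth moment at most $C\eta$. Let $\eta\downarrow0$. ∎

In particular $z_s$ lies in the closed quadrant. Every *flat interval*, meaning a maximal interval of constancy of $\tau$, is therefore a cone interval. This proves Theorem 1.5 for $\varrho\le0$. It also shows that $\Lambda_0=0$ for all $\varrho$.

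**Lemma 4.3.** *Almost surely, if $[a,b]$ is a flat interval or a maximal cone interval, then $B_s-B_a$ lies in the open quadrant for $a<s<b$. At $s=b$ it is a nonzero point of the boundary.*

*Proof.* The union of two intersecting cone intervals is a cone interval, and no cone interval is unbounded. So maximal cone intervals exist and are disjoint.

In either family, the left endpoint of the interval straddling a rational $q$ is determined by $\mathcal F_q$. Brownian motion leaves the closed quadrant immediately after touching its boundary, and it does not hit the corner. This proves everything except that $B_b-B_a$ lies on the boundary. For cone intervals that follows from maximality.

For flat intervals, consider the stopping time $b=\Lambda_{\tau_q}$ and the event that $z_b$ lies in the open quadrant. Let $\phi^+$ and $\phi^-$ be smooth probability densities on $(I_b,I_b+\sqrt h)$ and $(I_b-\sqrt h,I_b)$. Then

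$$\langle U_b,S_h\phi^+\rangle\ge cz_b^1,\qquad\langle V_b,S_h\phi^-\rangle\ge cz^2_b.$$

By Lemma A.1(b), these quantities differ from $\langle\bar U_{\tau_b+h},\phi^+\rangle$ and $\langle\bar V_{\tau_b+h},\phi^-\rangle$ by stochastic integrals with bracket at most $\Lambda_{\tau_b+h}-b$. This bound tends to zero with $h$. However, one of the last two pairings always vanishes, since $R\le L$. The event therefore has probability zero. ∎

**Lemma 4.4.** *Let $\varrho>0$. Let $\mathcal O$ be the union of either all flat intervals or all maximal cone intervals, and put $c(\mathcal O)=\mathbb E\int_{\mathcal O}e^{-s}ds$. For $s$ in an interval $[a,b]$ of the family, let $A_s=(M_s-M_a)(N_s-N_a)$ and $D_s=b-s$. Then, with $\beta=\pi/\arccos(-\varrho)\in(1,2)$,*

$$\mathbb E\int_{\mathcal O}e^{-s}A_s\,ds=\varrho\,c(\mathcal O),\qquad\mathbb E\int_{\mathcal O}e^{-s-2D_s}ds=(2^{\beta/2}-1)\,c(\mathcal O).$$

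*Proof.* Let $\theta$ be the exit time from the quadrant of $B$ started at $z$, and let $G(z)=\mathbb E_z(1-e^{-\theta})$. A linear map turns $B$ into standard Brownian motion and the quadrant into a wedge of angle $\pi/\beta$. In polar coordinates $(r,\vartheta)$ on this wedge,

$$G(z)=\big(c\,r^\beta+O(r^2)\big)\sin\beta\vartheta\qquad(r\downarrow0),\tag{4.4}$$

uniformly in $\vartheta$, with $c>0$.

To see this, solve $\frac12\Delta G-G=-1$ by separation of variables:

$$G=\sum_{n\text{ odd}}\frac4{n\pi}G_n(r)\sin n\beta\vartheta.$$

The radial Bessel equation gives $G_1=c'r^\beta+O(r^2)$ with $c'>0$, because $\beta<2$. The maximum principle gives $0\le G_n\le2r^2/(n^2\beta^2-4)$ for $n\ge3$. Now use $|\sin n\beta\vartheta|\le n\sin\beta\vartheta$.

Itô's formula and Brownian scaling give

$$\mathbb E_z\int_0^\theta e^{-s}M_sN_s\,ds=z^1z^2+\varrho G(z),\qquad \mathbb E_z\int_0^\theta e^{-s-2(\theta-s)}ds=G(\sqrt2z)-G(z).$$

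Since $z^1z^2=O(r^2\sin\beta\vartheta)$, (4.4) shows that these equal $(\varrho+o(1))G(z)$ and $(2^{\beta/2}-1+o(1))G(z)$ as $z\to0$.

Let $T_k$ be the successive stopping times at which $|B_s-B_a|$ first reaches $\delta$ in an interval of the family. Let $z_k$ be the value of $B_s-B_a$ at that time. By Lemma 4.3, the interval then lasts until the exit from the quadrant. The strong Markov property and monotone convergence give

$$\mathbb E\sum_ke^{-T_k}G(z_k)\uparrow c(\mathcal O)\qquad(\delta\downarrow0).$$

Decomposing the two integrals in the statement in the same way proves the lemma. ∎

We need one more identity. For $k\ge1$ put

$$P^k_s=\langle\mu_s,e^{-k|\cdot-I_s|}\rangle,\qquad Q_s^k=\langle\nu_s,e^{-k|\cdot-I_s|}\rangle.$$

Then $P_s^kQ_s^k=\langle\mu_s,e^{k\cdot}\rangle\langle\nu_s,e^{-k\cdot}\rangle$. These test functions may be used in (4.2), because $I$ is locally bounded. The product rule gives

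$$P^k_sQ^k_s=k^{-2}+k^2\int_0^sP^kQ^k\,d\tau+\varrho s+\int_0^s(Q^k\,dM+P^k\,dN).\tag{4.5}$$

By Lemma 4.2, $(P^k_s,Q^k_s)\downarrow z_s$ as $k\to\infty$.

*Proof of Theorem 1.6(b).* For $\varrho<0$ we have $z\equiv0$. The stochastic integrals in (4.5) tend to zero locally uniformly in probability, by dominated convergence. Take $s=\Lambda_t$. ∎

*Proof of Theorem 1.5 for $\varrho>0$.* Choose bounded stopping times $T_n\uparrow\infty$ before which $P^1,Q^1\le n$. Apply Itô's formula to $e^{-s}P_s^kQ_s^k$ using (4.5), drop the $d\tau$ term, and let $k\to\infty$. This gives

$$\varrho\,\mathbb E\int_0^{T_n}e^{-s}ds\le\mathbb E\int_0^{T_n}e^{-s}z_s^1z_s^2\,ds+\mathbb E\big[e^{-T_n}z^1_{T_n}z^2_{T_n}\big].$$

The last term vanishes as $n\to\infty$, since $|z_s|\le2\sup_{r\le s}|B_r|$. By the first identity of Lemma 4.4, $c(\mathcal O)=1$ for the flat intervals. So they cover almost every time, and hence so do the maximal cone intervals.

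The remaining length $D_s$ is at least as large for cone intervals as for flat intervals. The second identity of Lemma 4.4 forces the two lengths to agree almost everywhere. Thus almost every point of a maximal cone interval $[a,b]$ lies in a flat interval ending at $b$, and $\tau$ is constant on $[a,b]$. The remaining assertions follow from Proposition 4.1 and Lemma 4.2. ∎

### 4.3. Singularity of the clock

*Proof of Theorem 1.4(c).* We derive two properties, one valid $ds$-almost everywhere and one involving $d\tau$-typical times, and show that they are incompatible.

*Step 1: mass near the interface.* By the first part of Proposition 2.1 and Fatou's lemma, almost surely for Lebesgue-almost every $s$,

$$\liminf_{m\downarrow0}m^{-1}\big|\{0<U_s\le m\}\big|<\infty.$$

Hence $\limsup_{r\downarrow0}r^{-1}\mu_s([I_s-r,I_s])>0$. If $\mu_s$ has no atom, a dyadic decomposition turns this into

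$$\limsup_{r\downarrow0}r^{-1}\mu_s([I_s-2r,I_s-r])>0.\tag{4.6}$$

*Step 2: a positive local martingale.* Fix $n\in\mathbb N$ and $T>0$. While $h=T-\tau_s>0$, consider the integrated Wronskian

$$W_s=\int_{-n}^n\big(S_h\mu_s\,\partial_xS_h\nu_s-\partial_xS_h\mu_s\,S_h\nu_s\big)\,dx.$$

Its integrand equals

$$\iint p_h(x-y)p_h(x-y')\frac{y'-y}h\,\mu_s(dy)\,\nu_s(dy'),$$

which is nonnegative because the supports are ordered.

By (4.3) and its derivative in $y$, the four factors in $W$ are local martingales. The cross variations of the two products cancel. Thus $W$ is a nonnegative local martingale, and its bracket stays finite as $\tau_s\uparrow T$.

The coefficient of $dN$ in $dW$ is

$$\xi_s(T)=\int_{-n}^n\!\int p_h(x-y)p_h(x-I_s)\frac{I_s-y}h\,\mu_s(dy)\,dx.$$

Since $d\langle W\rangle\ge(1-\varrho^2)\xi^2ds$, we obtain

$$\Xi_n(T):=\int1_{\{\tau_s<T\}}\xi_s(T)^2\,ds<\infty.$$

Almost surely this holds for almost every $T$. Moreover, if $|I_s|<n$, $r$ is small and $T-\tau_s\in[r^2,2r^2]$, then

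$$\xi_s(T)\ge c\,r^{-2}\mu_s([I_s-2r,I_s-r]).\tag{4.7}$$

*Step 3: density points.* We now argue pathwise. Let $E_{n,j}=\{T\le j:\Xi_n(T)\le j\}$. By Tonelli's theorem, for Lebesgue-almost every $s$ and all $n,j$,

$$\int_{E_{n,j}\cap(\tau_s,\infty)}\xi_s(T)^2\,dT<\infty.\tag{4.8}$$

Let $\mathcal A$ be the set of $s$ such that $\mu_s$ has no atom and $\tau_s$ is a density point of some $E_{n,j}$ with $n>|I_s|$. The image of $d\tau$ under $\tau$ is Lebesgue measure. Together with Lemma 4.2, this shows that $\mathcal A$ carries $d\tau$.

Suppose that $s\in\mathcal A$ satisfies (4.6). By (4.7), infinitely many disjoint intervals $[\tau_s+r^2,\tau_s+2r^2]$ each contribute at least a fixed positive amount to (4.8). So (4.8) fails. By Step 1, $\mathcal A$ is therefore Lebesgue-null, and $\tau$ is singular. The rest of (c) follows from Theorem 1.2. ∎

## 5. Tightness and limit points

Let $\Gamma^\gamma(dt,dy)=\gamma u_t(y)v_t(y)\,dt\,dy$. It is the intensity of each of the two martingale measures $M^\gamma,N^\gamma$ in (1.1), and their cross variation is $\varrho\Gamma^\gamma$. Write $\Lambda_t^\gamma=\Gamma^\gamma([0,t]\times\mathbb R)$.

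The moment duality [2, Lemma 2.1] gives

$$\mathbb E\,u_t(y)v_t(y)=\mathbb E_{y,y}\big[1_{\{X^1_t<0<X^2_t\}}e^{\gamma\varrho L^{1,2}_t}\big]$$

for two independent Brownian motions with collision local time $L^{1,2}$. By Cauchy–Schwarz, $\mathbb E\Lambda^\gamma_t<\infty$.

Let $t^\gamma(a)$ be the inverse of $t\mapsto t+\Lambda^\gamma_t$, and let $s^\gamma(a)=\Lambda^\gamma_{t^\gamma(a)}$. Both functions are 1-Lipschitz.

**Lemma 5.1.** *For all $\gamma,T,K,a>0$ and $x\in\mathbb R$,*

$$\mathbb P\big(\Gamma^\gamma([0,T]\times[x,\infty))>K\big)\le\frac{2S_TU_0(x)}{\sqrt K},\tag{5.1}$$

$$\mathbb E\int\psi\,U^\gamma_{t^\gamma(a)}V^\gamma_{t^\gamma(a)}\,dx\le\frac{ae^{a/2}}\gamma.\tag{5.2}$$

*Proof.* The nonnegative martingale $S_{T-t}U^\gamma_t(x)$ has total bracket at least $\frac14\Gamma^\gamma([0,T]\times[x,\infty))$. Representing it as a time-changed Brownian motion gives (5.1).

For (5.2), mollify $U^\gamma$ and $V^\gamma$ at scale $\varepsilon$ and apply the product rule. Noise at $y$ changes $U^\gamma$ only to the left of $y$ and $V^\gamma$ only to its right. The spatial integral of the cross variation is therefore $O(\varepsilon)\,d\Lambda^\gamma$. As $\varepsilon\downarrow0$, the drift of $\int\psi U^\gamma V^\gamma$ becomes

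$$\Big(\tfrac12\int\psi''U^\gamma V^\gamma+\int\psi uv\Big)dt\le\tfrac12\int\psi U^\gamma V^\gamma\,dt+\gamma^{-1}d\Lambda^\gamma.$$

The passage to the limit is justified by the bounded second moments of $u,v$ at fixed $\gamma$. Multiply by $e^{-t/2}$ and stop at $t^\gamma(a)$. ∎

**Proposition 5.2.** *The processes $a\mapsto(t^\gamma(a),s^\gamma(a),U^\gamma_{t^\gamma(a)},V^\gamma_{t^\gamma(a)})$ are tight in $C([0,\infty),\mathbb R^2\times\mathcal H^2)$. In any limit point $(t,s,U,V)$, the function $s$ is a homeomorphism of $[0,\infty)$. Parametrizing by $s$ gives a solution of $(\mathbf{FB})^\varrho$ with clock $t\circ s^{-1}$.*

*Proof.* The energy estimate of Lemma A.1(a) holds for $U^\gamma,V^\gamma$ with the same proof, with $\|g\|_\omega^2\,ds$ replaced by $\|1\|_\omega^2\,d\Lambda^\gamma$. Bounded sets of monotone functions are relatively compact in $\mathcal H$. This gives compact containment. Each pairing with a test function has a Lipschitz bracket and a drift controlled by the energy. Jakubowski's criterion gives tightness.

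Along a subsequence we may also assume convergence of two further time-changed objects. The first is $\Gamma^\gamma$, as a measure on $[0,\infty)\times[-\infty,\infty]$. The second is the family of martingales $M^\gamma(\phi),N^\gamma(\phi)$, for $\phi$ in a countable dense set of smooth functions with $\phi'\in C_c^\infty$. We include $1$ and a bump function on each rational interval.

These martingales are bounded in $L^4$ on compact $a$-intervals. Their limits $\mathsf M(\phi),\mathsf N(\phi)$ are therefore martingales in the joint filtration, with brackets given by the limit $\Gamma$ and by $\varrho\Gamma$. The equations pass to the limit. For instance, if $\phi(y)=\int_{-\infty}^y\chi$,

$$\langle U_a,\chi\rangle=\langle U_0,\chi\rangle+\tfrac12\int_0^a\langle U,\chi''\rangle\,dt+\mathsf M_a(\phi).\tag{5.3}$$

By (5.1) and its mirror image, $t(a)\to\infty$ and $\Gamma$ does not charge $\pm\infty$. By (5.2), $U_aV_a=0$. As in (4.1), neither $U_a$ nor $V_a$ is ever identically zero.

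Apply the occupation argument (3.2) to $\langle\mu_a,\phi\rangle$ and $\langle\nu_a,\phi\rangle$ for the bump functions. It shows that $\Gamma$-almost every $(a,y)$ satisfies $y\in\operatorname{supp}\mu_a\cap\operatorname{supp}\nu_a$. Since the supports are ordered, this means $y=R_a=L_a$. Consequently

$$\mathsf M(\phi)=\int\phi(R)\,d\mathsf M(1),\qquad\mathsf N(\phi)=\int\phi(L)\,d\mathsf N(1),$$

because the differences have zero bracket. In (5.3) we have $\phi(R_a)=\langle1_{\{U_a>0\}},\chi\rangle$.

If $s$ were constant on an interval, then $t$ would increase there, and $U,V$ would follow the heat flow. Both would become strictly positive, contradicting $UV=0$. So $s$ is strictly increasing.

To see that $s$ is unbounded, take smooth probability densities $\chi^+$ on $(0,1)$ and $\chi^-$ on $(-1,0)$. When $t$ reaches $T$, one of $\langle U,\chi^+\rangle$ and $\langle V,\chi^-\rangle$ vanishes. Each is a deterministic term of size at least $c\sqrt T$ plus a martingale with bracket at most $s(\infty)$. Hence $\mathbb P(s(\infty)\le K)\le C/T$ for all large $T$, and this probability is zero.

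By Lévy's theorem, $(\mathsf M(1),\mathsf N(1))\circ s^{-1}$ is a planar Brownian motion with correlation $\varrho$. All requirements of Definition 1.3 now hold. ∎

## 6. Self-duality and uniqueness

For pairs $X=(\mu,\nu)$ and $\Phi=(\phi_1,\phi_2)$, let

$$\langle\!\langle X,\Phi\rangle\!\rangle=-\sqrt{1-\varrho}\,\langle\mu+\nu,\phi_1+\phi_2\rangle+i\sqrt{1+\varrho}\,\langle\mu-\nu,\phi_1-\phi_2\rangle,$$

and $F(X,\Phi)=\exp\langle\!\langle X,\Phi\rangle\!\rangle$. For nonnegative arguments $|F|\le1$. As $\Phi$ ranges over nonnegative pairs in $C_c^\infty$, these mixed Laplace–Fourier transforms determine the law of $X$; see [12] and [2, Section 5].

Let $X_s=(\mu_s,\nu_s)$ come from a solution of $(\mathbf{FB})^\varrho$. By (4.2), $F(X_s,\Phi)$ has drift

$$F(X_s,\Phi)\Big(\tfrac12\langle\!\langle X_s,\Delta\Phi\rangle\!\rangle\,d\tau_s+4(1-\varrho^2)(\phi_1\phi_2)(I_s)\,ds\Big).\tag{6.1}$$

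Let $\tilde X=(\tilde u,\tilde v)$ be an independent solution of (1.1) with rate $\gamma$, started from $\Phi$. Denote its intensity by $\tilde\Gamma$ and its total intensity by $\tilde\Lambda$. It satisfies the analogue of (6.1) for nonnegative tempered $C^2$ test functions, with $\int\phi_1\phi_2\,\tilde\Gamma(dt,dx)$ in the second term [2, Proposition A.5].

The variable $\tilde\Lambda_\infty$ is the total bracket of the nonnegative martingale $\langle\tilde u_t,1\rangle$. It is therefore tight uniformly in $\gamma$. The weights $e^{-\eta\Lambda}$ below will take the place of moment bounds.

**Lemma 6.1.** *For $\eta,T>0$ put*

$$O_\varepsilon=\mathbb E\int_0^Te^{-\eta\Lambda_t}\sup_x\int_x^{x+1}S_\varepsilon\bar\mu_t\,S_\varepsilon\bar\nu_t\,dy\,dt,$$

*and define $\tilde O_{\varepsilon,\gamma}$ in the same way from $\tilde X,\tilde\Lambda$. Then $O_\varepsilon\to0$ and $\limsup_{\gamma\to\infty}\tilde O_{\varepsilon,\gamma}\to0$ as $\varepsilon\downarrow0$.*

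*Proof.* By (4.3),

$$S_\varepsilon\bar\mu_t=S_{t+\varepsilon}\mu_0+n_t^\varepsilon,\qquad n_t^\varepsilon=\int_0^{\Lambda_t}p_{t+\varepsilon-\tau_s}(\cdot-I_s)\,dM_s.$$

On $\{\Lambda_t\le K\}$ we may stop this integral at time $K$. Use Itô's isometry and then integrate against $\eta e^{-\eta K}dK$. This gives

$$\mathbb E\int_0^Te^{-\eta\Lambda_t}\|n_t^\varepsilon-n_t^{\varepsilon'}\|_2^2\,dt\le\frac1\eta\int_0^T\|p_{h+\varepsilon}-p_{h+\varepsilon'}\|_2^2\,dh.$$

The right-hand side vanishes as $\varepsilon,\varepsilon'\downarrow0$, since $\|p_h\|_2^2=Ch^{-1/2}$. The same computation bounds $n^\varepsilon$ itself.

Let $\|f\|_*=\sup_x\|f\|_{L^2[x,x+1]}$. We have shown that $\bar\mu_t$ has a density for almost every $t$, and that $S_\varepsilon\bar\mu$ converges to it in the norm $(\mathbb E\int_0^Te^{-\eta\Lambda_t}\|\cdot\|_*^2dt)^{1/2}$. The same holds for $\bar\nu$, and for $\tilde u,\tilde v$ uniformly in $\gamma$.

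By Cauchy–Schwarz we may therefore set $\varepsilon=0$, at the cost of an error that vanishes uniformly in $\gamma$. Now $O_0=0$ because the supports are ordered, while

$$\tilde O_{0,\gamma}\le\gamma^{-1}\,\mathbb E\int_0^T e^{-\eta\tilde\Lambda}d\tilde\Lambda\le(\gamma\eta)^{-1}.\qquad∎$$

**Proposition 6.2.** *The law of $\bar X$ is the same for all solutions of $(\mathbf{FB})^\varrho$.*

*Proof.* Fix $t_0\ge0$, $T>0$ and an interval $A$ of length at most one. Let $\Theta$ be a function of finitely many $\bar X_t$ with $t\le t_0$, such that $|\Theta|\le1$. A superscript $y$ denotes spatial translation by $y$. Put

$$f_y(r,q)=\mathbb E\big[\Theta\,e^{-\eta(\Lambda_{t_0+r}+\tilde\Lambda_q)}F(\bar X_{t_0+r},S_\varepsilon\tilde X^y_q)\big].$$

We have

$$\int_0^T\!\big(f_y(r,0)-f_y(0,r)\big)dr=\int_0^T\!\big(f_y(T-q,q)-f_y(0,q)\big)dq-\int_0^T\!\big(f_y(r,T-r)-f_y(r,0)\big)dr.$$

Expand the first integrand on the right by (6.1). Expand the second by the analogue for $\tilde X$, after moving $S_\varepsilon$ to the other argument of $F$.

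By (4.3) and the supermartingale property, $\mathbb E(\bar\mu_t+\bar\nu_t)$ is dominated by Lebesgue measure. The Laplacian terms are therefore integrable, and they cancel by symmetry and Fubini's theorem. The terms containing $\phi_1\phi_2$, after integration over $y\in A$, are bounded by

$$4\eta^{-1}(\tilde O_{\varepsilon,\gamma}+O_\varepsilon),$$

with time horizon $t_0+T$. The terms produced by the exponential weights are bounded by

$$T\,\mathbb E\big[2-e^{-\eta\Lambda_{t_0+T}}-e^{-\eta\tilde\Lambda_T}\big].$$

Removing the weights from $f_y(r,0)$ and $f_y(0,r)$ costs at most twice this last amount. It tends to zero as $\eta\downarrow0$, uniformly in $\gamma$.

Let $\gamma\to\infty$, then $\varepsilon\downarrow0$, then $\eta\downarrow0$. Lemma 6.1 gives

$$\lim_{\varepsilon\downarrow0}\limsup_{\gamma\to\infty}\Big|\int_A\!\int_0^T\mathbb E\,\Theta\big(F(\bar X_{t_0+r},\Phi^y)-F(\bar X_{t_0},S_\varepsilon\tilde X_r^y)\big)dr\,dy\Big|=0.$$

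The second term depends on the solution only through the law of $(\Theta,\bar X_{t_0})$. The first is continuous in $y$ and right-continuous in $r$. Since $A$ and $T$ are arbitrary, that law determines $\mathbb E[\Theta F(\bar X_{t_0+r},\Phi)]$ for every $r$.

As $\Lambda_0=0$, the state $\bar X_0$ is the Heaviside pair. Induction now determines all finite-dimensional distributions. ∎

*Proof of Theorem 1.4(a),(b) and Theorem 1.6(a).* Existence and uniqueness in law are Propositions 5.2 and 6.2. The path properties in (b) are Proposition 4.1.

Diffusive rescaling maps solutions of $(\mathbf{FB})^\varrho$ to solutions, so the law of $\bar X$ is scale invariant. Corollary 2.2 and its mirror image therefore extend from almost every $t$ to every $t>0$. This is Theorem 1.6(a).

The set of fixed discontinuity times of $\bar X$ is countable and scale invariant, hence empty. By Lemmas 4.2 and 4.3, every flat interval produces a jump of $\bar X$. So almost surely no flat interval occurs at a given level $t$.

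Realize a convergent subsequence in Proposition 5.2 almost surely. Then $(U^\gamma_t,V_t^\gamma)\to(\bar U_t,\bar V_t)$ at every $t$ that is not the level of a flat interval. This gives convergence in the Meyer–Zheng topology and of finite-dimensional distributions. For $\varrho\le0$ the limit $t(a)$ is strictly increasing, so the convergence is locally uniform.

Finally, $U^\gamma-V^\gamma$ is monotone in $x$. Its limit is strictly positive to the left of the interface and strictly negative to the right. Hence $J^\gamma_{t^\gamma(a)}\to\bar I_{t(a)}$ locally uniformly in $a$. Since $\bar I$ is continuous, $J^\gamma\to\bar I$ locally uniformly. ∎

## Appendix: The linear equation

**Lemma A.1.** *Let $M$ be a Brownian motion, $\tau$ a clock, $Y_0\in\mathcal H$, and $g_s(x)$ a bounded predictable field.*

*(a) The equation $dY=\frac12\Delta Y\,d\tau+g\,dM$ has a unique continuous adapted $\mathcal H$-valued solution. Let $\omega=\psi(\lambda(\cdot-x_0))$ with $0<\lambda\le1$, and let $\|\cdot\|_\omega$ be the norm of $L^2(\omega\,dx)$. For stopping times $\sigma\le\zeta_K$,*

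$$\mathbb E\sup_{s\le\sigma}\|Y_s-S_{\tau_s}Y_0\|_\omega^2\le C_K\,\mathbb E\int_0^\sigma\|g_s\|_\omega^2\,ds.$$

*(b) If $\phi$ is smooth and decays exponentially together with its derivatives, then for $s\le\Lambda_T$,*

$$\langle Y_s,S_{T-\tau_s}\phi\rangle=\langle Y_0,S_T\phi\rangle+\int_0^s\langle g,S_{T-\tau}\phi\rangle\,dM.$$

*The same holds from any finite stopping time $b$, with $\mathcal F_b$-measurable $T$ and $\phi$.*

*(c) If $f\ge0$ is convex and $C^2$, with $f'$ and $f''$ bounded, then for $\sigma\le\zeta_K$,*

$$\mathbb E\,e^{-\tau_\sigma/2}\!\int\psi f(Y_\sigma)\le\int\psi f(Y_0)+\tfrac12\,\mathbb E\int_0^\sigma\!\!\int\psi f''(Y)g^2\,dx\,ds.$$

*Proof.* (a) The difference of two solutions is a function of $\tau_s$ that solves the heat equation with zero initial data and subexponential growth. It therefore vanishes.

If $g$ is a step process that is smooth in $x$, a solution is obtained pathwise by integration by parts and Duhamel's formula. For $D=Y-S_\tau Y_0$, Itô's formula and $\omega''\le\omega$ give

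$$d\|D\|_\omega^2\le\tfrac12\|D\|_\omega^2\,d\tau+\|g\|_\omega^2\,ds+2\langle D,g\rangle_\omega\,dM.$$

Multiply by $e^{-\tau/2}$ and apply the Burkholder–Davis–Gundy inequality to obtain the estimate. General $g$ follow by approximation.

(b) Apply the equation to the adapted test function $S_{T-\tau_s}\phi$, whose differential is $-\frac12\Delta S_{T-\tau_s}\phi\,d\tau_s$.

(c) Mollify in space and apply Itô's formula pointwise. The $d\tau$ term is $\frac12\int\psi''f(Y)-\frac12\int\psi f''(Y)(\partial_xY)^2$, which is at most $\frac12\int\psi f(Y)$. Remove the mollification by dominated convergence. ∎
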